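\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Skel}{Skel}

\title{Which Weinstein Manifolds Have Arboreal Skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Weinstein manifolds of dimension $2n\geq 6$ can be deformed to have an arboreal skeleton, with no restriction on the signs of the singularities. The tangent bundle must be stably polarized away from a codimension two locus around which the polarization makes a half turn, and this locus must have the homotopy type of a closed $(n-1)$-manifold with the matching tangent bundle. Every Weinstein $6$-manifold meets this condition. The condition also forces $2c_1^2=0$, so six is the largest dimension in which arborealization is always possible. It follows that the previously known necessary condition, an $\mathcal I$-structure, is not sufficient. In fact no tangential structure characterizes arborealizability.
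\end{abstract}
\maketitle

\section{Introduction}

The skeleton of a Weinstein domain is the compact isotropic set onto which the backward Liouville flow contracts it. The skeleton changes under Weinstein homotopy, and one would like to choose it so that the symplectic manifold can be read off from it. For this purpose Nadler \cite{N1,N2} proposed the arboreal singularities, of which there are finitely many in each dimension. Starkston \cite{St} worked with signed versions of these. She proved that a Weinstein manifold can be arborealized if the front projections between the pieces of its skeleton have only $\Sigma^{1,0}$ tangencies, which covers all Weinstein $4$-manifolds.

\'Alvarez-Gavela, Eliashberg and Nadler \cite{AGEN2} then proved that a Weinstein manifold has a \emph{positive} arboreal skeleton exactly when it has a polarization, that is, a field of Lagrangian planes. A polarization forces $2c_1=0$, so this leaves out many manifolds already in dimension six. For skeleta with arbitrary signs, \'Alvarez-Gavela, Large and Ward \cite{AGLW} established a necessary condition suggested by Pardon, the existence of an $\mathcal I$-structure. It implies $c_{2k+1}=c_1c_{2k}$ after inverting $2$, and by an observation of Galatius it always holds in dimensions at most ten \cite[\S3]{Wa}. Both \cite{AGEN2} and \cite{AGLW} raise the possibility that it is sufficient, and \cite[\S1.1]{AGLW} records as open whether arborealizability has any homotopy theoretic characterization. In this paper we give one.

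\begin{definition}\label{d:axis}
A \emph{polarization with axis $\Sigma$} of a Weinstein domain $W^{2n}$ consists of
\begin{itemize}
\item finite complexes $P,\Sigma$ and a homotopy equivalence $f:W\to \cU=P\cup_{\Sigma\times S^1}(\Sigma\times D^2)$;
\item a complex vector bundle $V$ on $\cU$ and a stable isomorphism $TW\cong f^*V$;
\item real bundles $E$ on $P$ and $E_\Sigma$ on $\Sigma$, with identifications $V|_P=E\otimes\C$ and $V|_{\Sigma\times D^2}=(E_\Sigma\otimes \C)\oplus\C$ under which
\[E=E_\Sigma\oplus e^{i\phi/2}\R\qquad\text{over }\Sigma\times\{e^{i\phi}\}.\]
\end{itemize}
The axis is \emph{smooth} if $\Sigma$ is a closed $(n-1)$-manifold, possibly empty or disconnected, and $E_\Sigma$ is stably isomorphic to $T\Sigma$.
\end{definition}

\begin{theorem}\label{t:main}
For a connected Weinstein domain $W$ of dimension $2n\geq6$ the following are equivalent.
\begin{enumerate}
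\item $W$ is Weinstein homotopic to a domain whose skeleton is arboreal with smooth boundary.
\item $W$ is Weinstein homotopic to a domain whose skeleton is generalized arboreal.
\item $W$ admits a polarization with smooth axis.
\end{enumerate}
\end{theorem}

We call such $W$ \emph{arborealizable}. The singularities are the smooth ones of \cite{AGEN1}, recalled in section \ref{s:arb}. We make no claim about Lagrangians which are only homeomorphic to Nadler's models. Condition (3) depends only on the homotopy type of $W$ and its stable complex tangent bundle. It tells us exactly how far Starkston's four dimensional theorem extends.

\begin{theorem}\label{t:six}
\begin{enumerate}
\item Every Weinstein domain of dimension six is arborealizable. So is every higher dimensional one with the homotopy type of a finite $3$-complex.
\item If $W$ is arborealizable, then for all $k\geq1$ we have, in integral cohomology,
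\[2c_1c_{2k-1}=0\qquad\text{and}\qquad 2(c_{2k+1}-c_1c_{2k})=0.\]
In particular $2c_1^2=0$.
\item If $W$ is the complement of a smooth cubic in $\C P^4$, then $W\times\C^k$ is not arborealizable for any $k\geq 0$.
\end{enumerate}
\end{theorem}

The second identity in (2) refines that of \cite{AGLW}, and the first is new. The complement of the cubic has dimension eight, so it has an $\mathcal I$-structure. Hence $\mathcal I$-structures are not sufficient. The first part of the next theorem shows that no other reduction of the structure group can take their place. The second part answers a question of Ward \cite[Question 1.2]{Wa}, who constructed an $8$-manifold homotopy equivalent to $S^4$ with no Fukaya category over the sphere spectrum and asked whether it has an arboreal skeleton.

\begin{theorem}\label{t:ex}
\begin{enumerate}
\item There are Weinstein domains $W,W'$ of dimension $16$ and a map $g:W'\to W$ with $g^*TW\cong TW'$, such that $W$ is arborealizable and $W'$ is not.
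\item Every Weinstein $8$-manifold homotopy equivalent to $S^4$ is arborealizable.
\end{enumerate}
\end{theorem}

We do not know whether $2c_1^2=0$ is the only obstruction in dimension eight.

Theorem \ref{t:main} is proved in two stages. In the first we show that the tangent planes of an arboreal skeleton form a polarization with an axis located at the negative singularities. The axis sits on the boundaries of the smooth pieces of the skeleton, which is how a manifold enters. In the second stage we isolate a given axis $N$ in a Weinstein subdomain, and replace that subdomain by $T^*N\times\C$, where the half turn has an explicit arboreal model. The replacement only attaches subcritical handles, and these can be cancelled inside the polarized part of $W$. The polarized part is then arborealized by the relative theorem of the preprint \cite{AGEN2}, stated as Theorem \ref{t:agen} below. Our existence results depend on that theorem, and our obstructions do not.

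Section \ref{s:setup} collects definitions and quoted results. The two stages occupy sections \ref{s:nec} and \ref{s:suf}. In section \ref{s:cons} we deduce Theorems \ref{t:six} and \ref{t:ex}.

\section{Technical set-up}\label{s:setup}

\subsection{Weinstein pairs}

We allow Morse--Bott zeros, possibly with boundary, as in \cite{St}. We write $\sim$ for Weinstein homotopy up to diffeomorphism and $\simeq$ for homotopy equivalence. Corners are rounded, and $\C^k$ and cotangent bundles stand for compact domains in them when convenient. The completion of $W$ is $\widehat W$, and we identify $\partial W$ with the space of trajectories of $\widehat W$ that escape to infinity.

A \emph{Weinstein hypersurface} $F$ in a contact manifold is a compact hypersurface on which some contact form restricts to a Weinstein structure. It can be shrunk into any neighborhood of its skeleton. If $F\subset\partial X$, then $(X,F)$ is a \emph{Weinstein pair}, and $\Skel(X,F)$ is the union of $\Skel X$ with the Liouville cone over $\Skel F$.

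Let $D$ be a compact manifold. Let $v$ be a gradient-like vector field on $D$, pointing inward along $\partial D$, whose eigenvalues at zeros have real part less than $1$. The Liouville field of $\lambda_v=p\,dq-d\langle p,v\rangle$ on $T^*D$ restricts to $v$ on the zero section. The \emph{generalized handle} $Y\times(T^*D,\lambda_v)$ can be attached to $X$ along any Weinstein hypersurface $Y\times T^*\partial D\subset\partial X$. Up to Weinstein homotopy the result does not depend on $v$ (see \cite[Lemmas 12.8--12.10]{CE} and \cite[\S2.5]{St}). For $Y=\C^{n-k}$ and $D=D^k$ this is an ordinary handle. For $D=[0,1]$ it gives the gluing $X_1\cup_FX_2$ of two pairs. We use the following standard facts \cite{Av,E}.

\begin{itemize}
\item[(W1)] The skeleton of $X_1\cup_FX_2$ consists of $\Skel(X_1,F)$ and $\Skel(X_2,F)$, joined by $\Skel F\times[0,1]$. Homotopies of the two pairs which agree on $F$ induce a homotopy of the gluing.
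\item[(W2)] After shrinking, any Weinstein homotopy of a hypersurface $F$ is realized by an isotopy through Weinstein hypersurfaces in a neighborhood of $F$.
\item[(W3)] If $F\times\C$ is glued to $X$ along the page $F\times\{-1\}$, then the pair $(X\cup_F(F\times\C),F\times\{1\})$ is homotopic to $(X,F)$.
\end{itemize}

To see (W3), enlarge $X$ by $F\times(\text{half-disk})$ with the form $\lambda_F+\tau\,dt$, and create a source and a saddle in the half-disk.

For Weinstein hypersurfaces in the same contact manifold, write $F_0\prec F$ if $F$ is obtained from $F_0$ by finitely many steps of two kinds: isotopy through Weinstein hypersurfaces, and passage to a hypersurface containing the previous one as a Weinstein subdomain.

\begin{lemma}\label{l:enlarge}
Suppose $F_0\prec F$ in $\partial G$. For every pair $(X_0,F_0)$ there is a pair $(X_1,F)$ with $G\cup_{F_0}X_0\sim G\cup_FX_1$. Here $X_1$ is the homotopy pushout of $X_0\leftarrow F_0\to F$, and the equivalence is homotopic to the map induced by the inclusions.
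\end{lemma}

\begin{proof}
For an isotopy use (W1) and (W2). For a subdomain, put $X_1=(F\times\C)\cup_{F_0\times\{1\}}X_0$ with the hypersurface $F\times\{-1\}$, and apply (W3) to $(G,F)$.
\end{proof}

\subsection{Weinstein surgery}

Let $V$ be a complex bundle on a space $\mathcal B$. A \emph{tangential map} is a map $f:X\to\mathcal B$ together with a stable isomorphism $TX\cong f^*V$. The next lemma is a standard form of Eliashberg's existence theorem; compare \cite{BCS}.

\begin{lemma}\label{l:surgery}
Let $(X^{2m},F)$ be a Weinstein pair with a tangential map to $\mathcal B$, and let $k\leq m$. Any element of $\pi_k(\mathcal B,X)$ is realized by a Weinstein $k$-handle, attached away from $F$, over which the tangential map extends. If $k=m\geq3$, the attaching sphere can be chosen loose in the complement of $F$.
\end{lemma}

\begin{proof}
By general position the boundary of the class is represented by a map $S^{k-1}\to\partial X$. The null-homotopy in $\mathcal B$ stably trivializes the contact structure $\xi$ along it. Since $U/U(m-1)$ is $(2m-2)$-connected, this trivialization comes from an isomorphism $\xi\cong(TS^{k-1}\oplus\R^{m-k})\otimes\C$. Gromov's h-principle realizes it by a framed isotropic immersion, which generically is an embedding missing $\Skel F$. For $k=m\geq3$ it can be made loose within its Legendrian regular homotopy class \cite[Chapter 7]{CE}. The tangent bundle of the handle is glued on by the chosen isomorphism, so the tangential map extends.
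\end{proof}

A Weinstein cobordism built from subcritical handles and from critical handles attached one at a time along loose spheres is flexible.

\begin{theorem}[{\cite[Corollary 14.2]{CE}}]\label{t:hcob}
A flexible Weinstein structure on a product cobordism of dimension at least six is homotopic to one without critical points.
\end{theorem}

\subsection{Arboreal singularities and their sheets}\label{s:arb}

Following \cite{AGEN1}, the \emph{arboreal} germs form the smallest class of Lagrangian germs which contains the point $T^*\R^0$ and is closed under symplectomorphisms, under $L\mapsto L\times\R$, and under the following cone operation. Let $\Lambda_1,\dots,\Lambda_k\subset S^*\R^n$ be germs at distinct points over $0$, each contactomorphic to the Legendrian lift of a germ in the class. Suppose that the front projection $\pi$ immerses every smooth piece, and that the fronts of strata of different $\Lambda_i$ are in general position. Then form the union $\R^n\cup\bigcup_iC(\Lambda_i)$ of the zero section with their Liouville cones.

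A Lagrangian is \emph{arboreal with smooth boundary} if each of its germs is arboreal or a smooth half-space. We obtain the \emph{generalized arboreal} germs by adding $L\mapsto L\times[0,\infty)$ to the list of operations. This allows the boundary points of \cite{AGEN1}, and also the cones over Legendrians with boundary which give the marked leaves in \cite{St}. In particular, (1) implies (2) in Theorem \ref{t:main}.

The pieces in the next lemma are the local form of Starkston's bones and joints.

\begin{lemma}\label{l:sheets}
Near any point $x$, a generalized arboreal Lagrangian $L$ is a union of Lagrangian submanifolds with corners $L_v\ni x$, called \emph{sheets}. They are indexed by the vertices of a rooted tree, ordered with the root smallest, and have the following properties.
\begin{enumerate}
\item[(a)] $L_v$ has a distinguished facet $\partial_uL_v\subset L_u$ for each $u<v$. Its other facets are called free. The sets $L_v^\circ=L_v\setminus\bigcup_{u<v}\partial_uL_v$ partition $L$ near $x$.
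\item[(b)] If $u<v<w$, then $\partial_vL_w\cap\partial_uL_v=\partial_vL_w\cap\partial_uL_w$.
\item[(c)] At $y\in\partial_uL_v$ put $H_{uv}=T_y\partial_uL_v\subset T_yL_u\cap T_yL_v$. Then $T_yL_u\neq T_yL_v$ exactly when $y\in L_u^\circ$. If also $y\in\partial_vL_w$, then $H_{uv}=H_{uw}$, and the inward sides of these hyperplanes in $T_yL_v=T_yL_w$ agree.
\item[(d)] The germs at $y$ of the sheets through $y$, and the relation $u<_yv$ defined by $y\in\partial_uL_v$, depend only on the germ of $L$ at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Products with $\R$ and $[0,\infty)$ preserve (a)--(c). For a cone, let the zero section be a new root $L_0$. For each sheet $\Lambda_v$ of one of the $\Lambda_i$, put $L_v=C(\Lambda_v)\cong\Lambda_v\times[0,\infty)$, which is embedded because the front of $\Lambda_v$ is. Put $\partial_0L_v=\pi(\Lambda_v)$ and $\partial_uL_v=C(\partial_u\Lambda_v)$. Then (a) and (b) are inherited, and so is (c) off the zero section. At $y=\pi(\zeta)$ with $\zeta\in\Lambda_v$ we have $T_yL_v=\ker\zeta\oplus\R\zeta$ and $H_{0v}=\ker\zeta$, with $\zeta$ pointing inward. These depend only on $\zeta$. Together with continuity this gives (c) on the zero section.

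For (d), note that by general position the tangent cone of $L$ at $x$ lies in the union of the root plane and finitely many half-planes, bounded by distinct hyperplanes of the root plane. So the only $n$-plane it can contain is the root plane. The other sheets have different tangent planes at $x$, so a smooth $n$-dimensional germ in $L$ through $x$ can only be the root sheet. At a point of $L_v^\circ$ on a free facet, $L$ is locally a product with a half-line and contains no such germ. Applying these remarks at every point shows that the interiors of the sheets are, locally, the maximal connected smooth $n$-manifolds in $L$. Finally, $u<_yv$ exactly when the generic points of some facet of $L_v$ through $y$ are interior to $L_u$.
\end{proof}

Let $T_y$ be the set of sheets through $y$. By (a) and (b), $<_y$ is a partial order on $T_y$ with a least element, the \emph{root at $y$}.

\begin{lemma}\label{l:generic}
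Let $\Lambda\subset S^*M$ be a compact arboreal Legendrian without boundary whose sheets are immersed by the front projection. After a $C^\infty$-small contact isotopy, $M\cup C(\Lambda)$ is arboreal, and the covectors in $\Lambda$ over any one point of $M$ are linearly independent.
\end{lemma}

\begin{proof}
This is the genericity argument of \cite[\S3.4]{St}. Contact isotopies move distinct points of $\Lambda$ independently. So by parametric transversality we may assume that the fronts of the strata through distinct points are in general position. The kernels of the covectors contain the tangent spaces of these fronts, so they too are in general position.
\end{proof}

\subsection{Angles and positivity}\label{s:pos}

Fix a compatible almost complex structure. For $u<_yv$, write the inward unit normal of $H_{uv}$ in $T_yL_v$ as $e^{i\theta_{uv}}r_{uv}$, where $r_{uv}\in T_yL_u$ is a unit normal of $H_{uv}$. Thus
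\[T_yL_u=H_{uv}\oplus\R r_{uv},\qquad T_yL_v=H_{uv}\oplus e^{i\theta_{uv}}\R r_{uv}.\]
Where $u$ is the root at $y$, the requirement $0<\theta_{uv}<\pi$ determines $\theta_{uv}$ and $r_{uv}$. By (b), these points form the complement of some facets of $\partial_uL_v$. Therefore $\theta_{uv}$ and $r_{uv}$ extend continuously to all of $\partial_uL_v$, and by (c)
\begin{equation}\label{e:angle}
\theta_{uv}\in\{0,\pi\}\quad\text{when $u$ is not the root at $y$.}
\end{equation}
These two values are the two signs of an arboreal singularity. We also have
\begin{equation}\label{e:branch}
(H_{uv},r_{uv},\theta_{uv})=(H_{uw},r_{uw},\theta_{uw})\quad\text{whenever }u<_yv<_yw.
\end{equation}
Indeed, this follows from (c) where $u$ is the root, and such points are dense in $\partial_uL_w\cap\partial_vL_w$.

We call $L$ \emph{positive} if no $\theta_{uv}$ takes the value $\pi$. Let $\Pi_y$ be the set of planes $T_yL_v$ and $H_{uv}\oplus e^{is}\R r_{uv}$ with $0\leq s\leq\theta_{uv}$. A Lagrangian plane is \emph{positive at $y$} if it is transverse to every plane in $\Pi_y$. This condition is open in the point and the plane together, and does not depend on the almost complex structure.

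No Lagrangian plane is transverse to a whole pencil $0\leq s\leq\pi$, so a field of positive planes can exist only if $L$ is positive. Conversely, suppose $L$ is positive. The planes transverse to the root plane at $y$ are graphs of quadratic forms $b$, and the positive ones are given by the inequalities $b(r_{uv},r_{uv})<\cot\theta_{uv}$ with $u$ the root. This set is convex and non-empty. Hence positive fields exist and are unique up to homotopy \cite[Lemma 2.2]{We}. They give the \emph{canonical polarization}. These are the notions of \cite{AGEN2}, up to an overall sign convention which can be reversed by replacing $\lambda$ with $-\lambda$. That replacement does not change Liouville fields or skeleta.

\begin{theorem}[{\cite[Theorem 1.5 and Remark 1.6]{AGEN2}}]\label{t:agen}
Let $(X,F)$ be a Weinstein pair, where $F$ is empty or has a positive arboreal skeleton without boundary. Let $\eta$ be a polarization of $X$ which restricts to the canonical polarization of $F$. After a Weinstein homotopy fixed near $F$, there is a closed smooth Legendrian $B\subset\partial X\setminus F$ such that $\Skel(X,F\sqcup T^*B)$ is positive arboreal, has no boundary in the interior of $X$, and has canonical polarization homotopic to $\eta$.
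\end{theorem}

By (W3), gluing on $T^*B\times\C$ then turns $B$ into a smooth boundary of the skeleton without changing the Weinstein homotopy class. Since $U(m)/O(m)\to U/O$ is $m$-connected and a Weinstein pair of dimension $2m$ has cells of dimension at most $m$, a stable polarization suffices in Theorem \ref{t:agen}.

\section{The axis of an arboreal skeleton}\label{s:nec}

We first show that an axis only needs to factor through a manifold.

\begin{lemma}\label{l:axis}
Let $W^{2n}$ have a polarization with axis $\Sigma$. Suppose $\Sigma\times\{1\}\to P$ is homotopic to a composition $\Sigma\to N\xrightarrow{g}P$, where $N$ is a compact $(n-1)$-manifold and $g^*E$ is stably isomorphic to $TN$. Then $W$ has a polarization with smooth axis.
\end{lemma}

\begin{proof}
The stable tangent bundle of the double of $N$ is pulled back by the folding map, so we may assume $N$ is closed. Let $A$ be the homotopy pushout of $\Sigma\times S^1\leftarrow\Sigma\times\{1\}\to N$. It maps to both $P$ and $N\times S^1$, and we let $P'$ be the homotopy pushout of these two maps. Then $P'\cup(N\times D^2)$ is obtained from $\cU$ by attaching $N\times D^2$ along $(\Sigma\times D^2)\cup_{\Sigma\times\{1\}}N$. The latter space maps to $N\times D^2$ by a homotopy equivalence, so $P'\cup(N\times D^2)\simeq\cU$.

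After stabilizing, the splitting $E=E_\Sigma\oplus\R$ over $\Sigma\times\{1\}$ extends to a splitting $g^*E=E_N\oplus\R$. Extend $V$ over $N\times D^2$ as $(E_N\otimes\C)\oplus\C$, and extend $E$ over $N\times S^1$ as $E_N\oplus e^{i\phi/2}\R$.
\end{proof}

\begin{proof}[Proof that (2) implies (3) in Theorem \ref{t:main}]
Let $L$ be a generalized arboreal skeleton of $W$. We first pull its sheets apart. Put
\[\widetilde L=\{(y,t)\mid y\in L,\ t\in|T_y|\},\]
where the order complex $|T_y|$ consists of the probability measures on $T_y$ supported on a chain. Locally, $\widetilde L$ is the union over all chains $v_0<\dots<v_k$ of the products of the face $\bigcap_{i<k}\partial_{v_i}L_{v_k}$ with a $k$-simplex. By Lemma \ref{l:sheets}(d) these local descriptions are compatible.

Both $L$ and $\widetilde L$ are built locally by attaching finitely many manifolds with corners along faces, so they are compact ANRs. The same applies to the subspaces used below, and all have finite homotopy type \cite{Wst}. Each $T_y$ has a least element, so $\widetilde L\to L$ has contractible fibers and is a homotopy equivalence \cite{Sm}. The Liouville flow shows that $L\simeq W$. Let $V$ be the pullback of $TW$ to $\widetilde L$.

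Call $v$ \emph{dominant} at $(y,t)$ if $t(v)>\frac12$. At a point with no dominant vertex, set $E=T_yL_w$, where $w$ is the largest vertex in the support of $t$. By Lemma \ref{l:sheets}(c), all members of a chain other than the first have the same tangent plane. So this formula is continuous wherever $t$ is not concentrated at one vertex.

Now suppose $v$ is dominant, and let $a$ and $c$ be the total masses of $t$ below and above $v$. The point $(a,c)$ lies in the triangle $\nabla=\{a,c\geq0,\ a+c\leq\frac12\}$. Choose a disk $D$ in the interior of $\nabla$, and a map $\rho:\nabla\setminus\mathring D\to\R/\Z$ with these properties:
\begin{itemize}
\item $\rho=0$ near the sides $c=0$ and $a+c=\frac12$;
\item near the side $a=0$, $\rho$ has a real lift running from $0$ at $c=0$ to $1$ at $c=\frac12$;
\item $\rho=\phi/2\pi$ on $\partial D$, for a suitable identification of $D$ with $D^2$.
\end{itemize}
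If $c=0$, set $E=T_yL_v$. If $c>0$, choose $w>v$ in the support of $t$. By \eqref{e:branch}, the triple $(H,r,\theta)=(H_{vw},r_{vw},\theta_{vw})$ does not depend on $w$. For $(a,c)\notin\mathring D$ set
\[E=H\oplus e^{i\theta\rho(a,c)}\,\R r,\]
using the real lift near $a=0$. If $a>0$ then $v$ is not the root, so $\theta\in\{0,\pi\}$ by \eqref{e:angle} and the formula makes sense. Near $c=0$ it gives $T_yL_v$. Near $a+c=\frac12$ it gives $T_yL_w$. So it matches the previous definitions continuously.

The remaining points have a dominant vertex $v$ and $(a,c)\in D$. They form a product $\widetilde\Sigma\times D$, where $\widetilde\Sigma$ is the space of tuples $(y,v,t_-,t_+)$ with $t_-$ and $t_+$ in the order complexes of the vertices below and above $v$. The function $\theta$ is locally constant on $\widetilde\Sigma$. Where $\theta=0$, extend $E$ over $D$ as $T_yL_v$. Let $\Sigma$ be the set where $\theta=\pi$, and put $P=\widetilde L\setminus(\Sigma\times\mathring D)$. Over $\Sigma\times D$ we have $V=(H\otimes\C)\oplus\C r$, and over $\Sigma\times\partial D$ we have $E=H\oplus e^{i\phi/2}\R r$. This is a polarization with axis $\Sigma$.

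Let $\Delta\subset P$ be the set where $t$ is concentrated at one vertex. Locally $\Delta$ is the disjoint union of the sheets, so it is a compact smooth $n$-manifold with corners, and $E|_\Delta=T\Delta$. Move $(a,c)$ from the base point of $\partial D$ to $(0,0)$ within $\nabla\setminus\mathring D$, keeping $v$ dominant. This is a homotopy in $P$ from $\Sigma\times\{1\}$ to the map $(y,v,t_-,t_+)\mapsto(y,v)\in\Delta$. Since $v$ is not the root at $y$, this map lands in $\partial\Delta$. Push $\partial\Delta$ inward to a smooth closed hypersurface $N$. Then $E|_N=TN\oplus\R$, and Lemma \ref{l:axis} applies.
\end{proof}

\section{Arborealizing along an axis}\label{s:suf}

Throughout this section $n\geq 3$, $N$ is a closed $(n-1)$-manifold, and $\cU=P\cup(N\times D^2)$. We write $R$ for the ribbon of a standard Legendrian unknot in a contact $3$-ball, so that $R\simeq S^1$.

\subsection{Isolating the axis}

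The following proposition is a Weinstein version of transversality to $N\times\{0\}$. Attaching spheres are put in a similar product position with respect to walls of codimension one in \cite{AGEN3}.

\begin{prop}\label{p:belt}
For any map $f:W^{2n}\to\cU$ there are a Weinstein domain $Y^{2n-4}$ and a Weinstein pair $(X,Y\times R)$ with
\[W\sim(Y\times\C^2)\cup_{Y\times R}X.\]
Moreover, $f$ is homotopic to a map given on the three pieces by $h:Y\to N$, by $h\times\mathrm{id}:Y\times S^1\to N\times S^1$, and by a map $X\to P$.
\end{prop}

\begin{proof}
Give $T^*\R^2$ the form $\lambda_H=2p\,dq+q\,dp$, which is $\lambda_v$ for $v=-q\partial_q$. A \emph{belt} of type $Y$ is a properly embedded submanifold $C\subset\widehat W$, together with an identification, preserving Liouville forms, of a neighborhood of $C$ with a neighborhood of $\widehat Y\times T_0^*\R^2$ in $\widehat Y\times T^*\R^2$. We claim that after homotopies of $W$ and $f$ there is a belt $C$ such that $f$ is transverse to $N\times\{0\}$, with preimage $C$ and induced normal framing homotopic to $dq$.

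We argue by induction over a handle decomposition. Suppose the claim holds for $W'$, and let $S\subset\partial W'$ be the attaching sphere of the next handle, of index $k$.

The trajectories in $\Skel Y\times(T_0^*\R^2\setminus0)$ form a stratified subset of $\partial W'$ of dimension at most $n-1$, so generically $S$ misses them. Near the rest of $\partial C$ the contact manifold is $(\partial Y\times T^*\R^2,\alpha_Y+\lambda_H)$, and $\partial C=\{q=0\}$. Applying the Reeb flow of $\alpha_Y$ for time $p\cdot q$ changes the form to $\alpha_Y+p\,dq$, and fixes $\{q=0\}$ and $\{p=0\}$ pointwise.

Generically $S$ is transverse to $\{q=0\}$. Call the intersection $S'$. Since $S$ is isotropic and transverse to $\{q=0\}$, the projection of $S'$ to $\partial Y$ is an isotropic immersion. It is generically an embedding, because $2\dim S'\leq2n-6<\dim\partial Y$. So near $S'$ the sphere $S$ is the trace of a family of isotropic embeddings $j_q:S'\to\partial Y$, with $p=-\alpha_Y(\partial_qj_q)$.

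Write $j_q=g_qj_0$ for contactomorphisms $g_q$ with $g_0=\mathrm{id}$. The maps $(y,q)\mapsto(g_{sq}y,q)$, for $s\in[0,1]$, lift to a contact isotopy which takes $j_0(S')\times\{p=0\}$ to $S$ near $q=0$. Its Hamiltonian vanishes on $\{q=0\}$, so after being cut off it still preserves $\partial C$. We may therefore assume that $S$ meets $\partial C$ only in $S'\subset\partial Y$, and that nearby $S=S'\times\{p=0\}$.

Extend $f$ over the core disk $D^k$ transversally to $N\times\{0\}$. The preimage is a framed submanifold $D'$ with boundary $S'$, and it has a tubular neighborhood $D'\times D^2$ extending that of $S'$. Choose $v$ on $D^k$ so that $v=v'-q\partial_q$ near $D'$, with $v'$ a field on $D'$. Near $D'$, the handle $\C^{n-k}\times(T^*D^k,\lambda_v)$ is then the product of $\C^{n-k}\times(T^*D',\lambda_{v'})$ with $(T^*\R^2,\lambda_H)$. The symplectic normal bundles of $S$ in $\partial W'$ and of $S'$ in $\partial Y$ agree along $S'$. So by the isotropic neighborhood theorem we may choose the attaching map to be a product near $S'$. The belt then extends across the handle as $\{q=0\}$, with $Y$ replaced by $Y\cup(\C^{n-k}\times T^*D')$. This proves the claim.

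The unstable manifolds of the zeros in $C$ lie in $C$, so we can reorder the critical values to make these zeros the highest. Then $W$ is obtained from a sublevel set $X$ by attaching $Y\times T^*D^2$, and after a radial homotopy $f$ maps $X$ into $P$. Finally, replace $v=-q\partial_q$ on $D^2$ by a field with a source at the center and a circle of sinks around it. This divides $Y\times T^*D^2$ into $Y\times\C^2$ and $Y\times R\times T^*[0,1]$.
\end{proof}

\subsection{Placing a positive skeleton in a cosphere bundle}

Let $\nu$ be the vertical polarization of $T^*N$, which we identify with the pullback of $TN$. Let $\bar\nu\subset\xi$ be the tangent planes to the fibers of $\pi:S^*N\to N$, so that $\nu=\bar\nu\oplus\R$.

\begin{prop}\label{p:embed}
Let $Y^{2n-4}$ have a positive arboreal skeleton $K$ without boundary, with canonical polarization $\eta$. Suppose given $h:Y\to N$ and a stable isomorphism $\eta\cong h^*TN$. After shrinking $Y$, there is a contact embedding
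\[j:(Y\times(-\varepsilon,\varepsilon),\lambda_Y+dt)\to S^*N\]
such that $j^*\bar\nu$ is positive along every $K\times\{t\}$. The map $\pi j$, together with the induced isomorphism $\eta\oplus\R\cong(\pi j)^*TN$, is stably homotopic to the given data.
\end{prop}

\begin{proof}
Since $\dim K=n-2$, the stable isomorphism comes from an isomorphism $\eta\oplus\R\cong h^*TN$. This gives a \emph{formal solution}: a map $K\to S^*N$, covered by a conformally symplectic isomorphism $\Phi:TY|_K\to\xi$ for which $\Phi^{-1}\bar\nu$ is positive. We deform it to the differential of a contact immersion, one stratum of $K$ at a time in order of increasing dimension.

Suppose this has been done near the lower strata, and let $S$ be the next stratum. The root sheets along $S$ form a smooth $(n-2)$-manifold $\Delta\supset S$. Since $\Phi(T\Delta)$ is transverse to $\bar\nu$, the map $d\pi\circ\Phi:T\Delta\to TN$ is a monomorphism with co-oriented image. By Hirsch's theorem \cite{H} it is homotopic to the differential of an immersion $\Delta\to N$, relative to the region already treated. Let $j|_\Delta$ be the conormal lift of this immersion.

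The homotopy is induced by a path of isomorphisms between fibers of $TN$, and this path lifts to a path of isomorphisms between fibers of $(\xi,\bar\nu)$. After composing $\Phi$ with it, $\Phi|_{T\Delta}$ and $dj|_{T\Delta}$ differ by a symplectic shear fixing $\bar\nu$ pointwise, and such shears form a contractible group. So we can arrange that $\Phi|_{T\Delta}=dj|_{T\Delta}$. These changes leave $\Phi^{-1}\bar\nu$ unchanged, and they extend to $K$ by a cut-off.

The relative Legendrian neighborhood theorem now extends $j|_\Delta$ to a contact immersion near $S$, whose differential on the contact planes along $\Delta$ is $\Phi$. Positivity is an open condition. Hence $dj$ is a formal solution on a neighborhood of $S$ in $K$, and we can interpolate between it and $\Phi$. This completes the inductive step.

We end with a contact immersion of a neighborhood of $K$. Since $2\dim K<\dim S^*N$, precomposing with a generic small contact isotopy makes it injective on $K$, and therefore near $K$.
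\end{proof}

\subsection{An arboreal model for the half turn}

Let $Y\subset S^*N$ be a Weinstein hypersurface with a standard neighborhood $j$. Choose a fiberwise star-shaped domain $Q\subset T^*N$ for which $\lambda_N|_{\partial Q}$ pulls back under $j$ to $\lambda_Y+dt$. Give $\C=T^*\R_z$ a Weinstein structure whose skeleton is a long interval $I$, and which is the cotangent structure over $I$ \cite[\S3.1]{St}. Put
\[G=Q\times\C,\qquad\Skel G=N\times I.\]
Then $\partial G$ contains $T^*N\times\mathring I\subset S^*(N\times I)$, with the contact form $\lambda_N-dz$.

Let $Z_Y^s$ be the Liouville flow of $Y$. The map $(y,t,\tau)\mapsto\tau\cdot j(Z_Y^{-\log\tau}y,t)$ pulls $\lambda_N$ back to $\lambda_Y+\tau\,dt$. We obtain a chart
\[Y\times\HH\subset\partial G,\qquad\HH=\{|t|<\varepsilon,\ \tau\geq1,\ z\in\mathring I\},\]
with contact form $\lambda_Y+\tau\,dt-dz$. Placing $R$ in a small ball in $\HH$ gives a Weinstein hypersurface $Y\times R\subset\partial G$.

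\begin{lemma}\label{l:subcrit}
Up to homotopy, $(G,Y\times R)$ is obtained from $(Y\times\C^2,Y\times R)$ by attaching subcritical handles away from the hypersurface.
\end{lemma}

\begin{proof}
The construction $(Q,Y)\mapsto(Q\times\C,Y\times R)$ makes sense for any Weinstein pair and respects homotopies of pairs. It takes $(Y\times\C,Y\times\{1\})$ to $(Y\times\C^2,Y\times R)$. By (W3), $(Q,Y)$ is obtained from $(Y\times\C,Y\times\{1\})$ by attaching handles away from the hypersurface, and these have index at most $n-1$. Now multiply by $\C$.
\end{proof}

\begin{prop}\label{p:model}
Let $Y$ and $j$ be as in Proposition \ref{p:embed}. After a small perturbation of $j$, there is a Weinstein hypersurface $F\subset\partial G$ with $Y\times R\prec F$ and the following properties.
\begin{enumerate}
\item $\Skel F$ is positive arboreal without boundary, and $\Skel(G,F)$ is arboreal with smooth boundary away from $F$.
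\item Up to homotopy over $N$, $F$ is the union of $Y\times S^1$ and three copies of $N$, attached along three fibers $Y\times\{pt\}$ by $\pi j$.
\item The canonical polarization of $F$ is stably homotopic to $\nu\oplus e^{i\phi/2}\R$. Here $e^{i\phi}:F\to S^1$ is the projection on $Y\times S^1$ and is constant on each copy of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a family of surfaces.} In the strip $\{|t|<\varepsilon,\ \tau\geq1\}$ choose three disjoint half-disks $D_0,D_1,D_2$, ordered from left to right, with their diameters on $\tau=1$. On each, deform $\tau\,dt$ by compactly supported exact forms so as to create a radial source and a saddle. At the end of the deformation, all but one of the trajectories leaving the source reach the curved side of the half-disk. Choose two opposite ones. Let $t_1<t_2$, $t_3<t_4$ and $t_5<t_6$ be the $t$-coordinates of their exit points from $D_0$, $D_1$ and $D_2$.

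Draw three arches $\gamma_{13},\gamma_{45},\gamma_{26}$ in the half-plane $\tau\geq0$, where $\gamma_{ab}$ joins $(t_a,0)$ to $(t_b,0)$. Each is vertical until it has left the half-disks and has $\dot t>0$ between its two vertical ends. Let $\gamma_{45}$ lie under $\gamma_{26}$, and let $\gamma_{13}$ cross $\gamma_{26}$ exactly once. By adjusting the heights, arrange that the areas $A_{ab}=\int_{\gamma_{ab}}\tau\,dt$ satisfy $A_{13}+A_{45}=A_{26}$. Place the half-disks at the heights $z_0=0$, $z_1=A_{13}$ and $z_2=A_{26}$. The arches then lift to Legendrian arcs joining the corresponding heights. The lifts are disjoint, because the difference of heights at the crossing is the area of the lobe bounded by $\gamma_{13}$, $\gamma_{26}$ and $\tau=0$.

Attach thin Weinstein $1$-handles to the half-disks along these arcs. Realize the deformations of the forms on the half-disks by taking graphs in the $z$-direction. We obtain a family of embedded surfaces $S_s\subset\HH$, for $s\in[0,1]$. The only zeros of $S_0$ are the three saddles in the handles. In $S_1$, the stable manifolds of these saddles run into the sources and form a smooth Legendrian knot $U$. The projection of $U$ to the $(t,\tau)$-plane has a single double point. So $U$ is an unknot with $tb=-1$, and it is standard by \cite{EF}.

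\emph{Step 2: the hypersurface.} The sets
\[F^s=\bigcup_{i=0}^2(Q\times\{z_i\})\ \cup\ (Y\times S_s)\]
form an isotopy of Weinstein hypersurfaces in $\partial G$. The product of $Y$ with the ribbon of $U$ is a Weinstein subdomain of $F^1$. Hence $Y\times R\prec F^0$, and (2) holds for $F^0$.

Put $K_t=j(K\times\{t\})$. By Lemma \ref{l:generic} we may perturb $j$ so that the front of $K_{t_1}\cup\dots\cup K_{t_6}$ is in general position. The skeleton $\Lambda$ of $F^0$ consists of the three zero sections $N\times\{z_i\}$, and of the sets swept out by $(\tau K_t,z)$ as $(t,\tau,z)$ runs along the three arcs. Near $N\times\{z_i\}$ it is the zero section together with the cones over two of the $K_{t_a}$. Elsewhere it is locally $K\times\R$. So $\Lambda$ is arboreal without boundary.

\emph{Step 3: its polarization.} Identify $TF^0$ with $T(T^*N)$ by projecting along $\partial_z$. Over a point of an arch $\gamma$ with $\tau>0$, this space splits as $\xi\oplus\R^2_{t,\tau}$, and $\nu=\bar\nu\oplus\R\partial_\tau$. Define a Lagrangian field $\mu$ on $\Lambda$ by $\mu=\bar\nu\oplus\R\dot\gamma$ over the arches and $\mu=\nu$ on the zero sections. It is continuous because the arches have vertical ends.

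Over an arch, the planes in the sets $\Pi_y$ of $\Lambda$ are $m\oplus\R\dot\gamma$, where $m$ is one of the corresponding planes for $K$. Since $\bar\nu$ is positive along $K$, each of them meets $\mu$ in exactly a line. As $\tau\to0$ they converge to the conormal planes $\ker\zeta\oplus\R\zeta$, for $\zeta\in K_{t_a}$, and these also meet $\mu$ in a line. Together these planes form a compact family. So $e^{is}\mu$ is transverse to all of them for small $s>0$.

Choose the almost complex structure so that $\nu=iTN$ along the zero sections. The remaining planes in the sets $\Pi_y$ are then $TN$ and $\ker\zeta\oplus e^{i\vartheta}\R r$ with $0\leq\vartheta\leq\pi/2$. These are also transverse to $e^{is}\nu$. Thus $e^{is}\mu$ is a positive field. It follows that $\Lambda$ is positive and that $\mu$ represents its canonical polarization.

Along each arch, traversed from left to right, $\mu$ differs from $\nu$ by a half turn of the line $\R\partial_\tau$, in the same sense for all three. Inside $\nu\oplus\R$ we can rotate $\partial_\tau$ to the extra summand. This gives a homotopy from $\mu\oplus\R$ to $\nu\oplus e^{i\phi/2}\R$, where $e^{i\phi}$ is constant over the half-disks and goes once around the circle along each arch. The knot $U$ traverses two arches in one direction and one in the other, so $e^{i\phi}$ has degree $\pm1$ on $U$. The standard unknot is Legendrian isotopic to its reverse, so we may choose the isotopy from $R$ to the ribbon of $U$ to make the degree $+1$. This proves (3).

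\emph{Step 4: removing the tangencies.} It remains to make the front of $\Lambda$ in $N\times I$ immersed. On a Legendrian we have $dz=\lambda_N$, so it suffices that each sheet project to $N$ by a local diffeomorphism. This is clear for the zero sections. Over an arch, a sheet projects by $(y,u)\mapsto\pi j(y,t(u))$. The directions along $K$ map onto $\ker j$, and $\partial_u$ pairs with the covector $j$ to give $\dot t$. So the Jacobian is a positive multiple of $\dot t\geq0$, and it vanishes exactly on the vertical ends.

Choose fields $b_0,b_1,b_2$ of quadratic forms on $T^*N$ as follows. If an arch starts in $D_i$ at $t_a$, we require $b_i$ to be positive on $K_{t_a}$. If an arch finishes in $D_i$ at $t_a$, we require $b_i$ to be negative on $K_{t_a}$. This is possible at each point of $N$, because the covectors involved are linearly independent. The conditions are open and convex, so a partition of unity gives global fields.

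Take a compactly supported contact isotopy which, near the vertical ends at height $z_i$, lifts the Hamiltonian flow with $\dot q=b_i(p,\cdot)$. After time $s$, the Jacobian on a vertical end is a positive multiple of $s\,\dot\tau\,b_i(j,j)+O(s^2)$, and $\dot\tau\,b_i(j,j)>0$ by our choice of signs. So the Jacobian is non-negative at $s=0$, and has positive $s$-derivative wherever it vanishes. By compactness it is positive everywhere for small $s>0$. A further small contact isotopy, from Lemma \ref{l:generic}, makes $(N\times I)\cup C(\Lambda)$ arboreal with the smooth boundary $N\times\partial I$. Let $F$ be the image of $F^0$ under these isotopies.
\end{proof}

\subsection{Proof that (3) implies (1) in Theorem \ref{t:main}}

Let $f:W\to\cU$ be a polarization with smooth axis $N$. If $N$ is empty, then Theorem \ref{t:agen} applies directly, so assume it is not. Proposition \ref{p:belt} gives
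\[W\sim(Y_0\times\C^2)\cup_{Y_0\times R}X_0.\]
The stable isomorphism $TW\cong f^*V$ makes $h:Y_0\to N$ a tangential map for the bundle $TN\otimes\C$.

\emph{Step 1: arborealizing the axis.} By Lemma \ref{l:surgery}, we can attach handles to $Y_0$ to get a domain $Y_1$ with an $(n-2)$-connected tangential map $h:Y_1\to N$. Then $h^*TN$ is a stable polarization of $Y_1$. Apply Theorem \ref{t:agen} to it, and form the double $Y=Y_1\cup_{T^*B}Y_1$. The skeleton $K$ of $Y$ is positive arboreal without boundary.

As a real bundle, the canonical polarization $\eta$ of $Y$ consists of two copies of that of $Y_1$, glued by a reflection in a trivial line summand. So it is stably pulled back by the folding map $Y\to Y_1$. Therefore $h$ and the stable isomorphism $\eta\cong h^*TN$ extend from the first copy of $Y_1$ to $Y$.

Apply Propositions \ref{p:embed} and \ref{p:model} to obtain $F\subset\partial G$. Up to Weinstein homotopy, $Y_0$ is a subdomain of $Y$. So (W2) gives a Weinstein hypersurface $Y_0\prec Y$ in $S^*N$, and
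\[F_0:=Y_0\times R\ \prec\ Y\times R\ \prec\ F.\]

\emph{Step 2: inserting the model.} Put $W_1=G\cup_{F_0}X_0$. By Lemma \ref{l:subcrit}, $W_1$ is obtained from $W$ by attaching subcritical handles. The projection $G\to N$ is tangential by means of $\nu$. By the last sentence of Proposition \ref{p:embed}, it agrees on $Y_0\times\C^2$ with the tangential map $f$, up to homotopy. So $f$ extends to a tangential map $W_1\to\cU$.

By Lemma \ref{l:enlarge}, $W_1\sim G\cup_FX_1$, where $X_1$ is the homotopy pushout of $X_0\leftarrow F_0\to F$. In this decomposition $f$ is given by the projection $G\to N$, the map $(\pi,e^{i\phi}):F\to N\times S^1$, and a map $X_1\to P$. The pullback of $E$ is a stable polarization of $X_1$. On $F$ it is $\nu\oplus e^{i\phi/2}\R$, which is the canonical polarization by Proposition \ref{p:model}(3).

\emph{Step 3: cancelling the new handles.} Let $F'$ be the homotopy pushout of $Y_1\times S^1\leftarrow Y_1\times\{1\}\to N$. By Proposition \ref{p:model}(2), the map $F_0\to F$ factors through $F'$, compatibly with the maps to $N\times S^1$. Up to homotopy, $N$ is obtained from $Y_1$ by attaching cells of dimension at least $n-1$. Hence $F'\to N\times S^1$ is $(n-1)$-connected.

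Let $X'$ be the homotopy pushout of $X_0\leftarrow F_0\to F'$. Then $X'$ maps to $X_1$ over $P$, and $N\cup_{F'}X'\simeq W_1$. We will attach cells to $X'$ along elements of $\pi_k(P,X')$ with $k\leq n$. Each time, we attach to $X_1$ the corresponding handle from Lemma \ref{l:surgery}, away from $F$ and loose if $k=n$. We keep the names $X'$, $X_1$ and $W_1$ for the results. The equivalence $N\cup_{F'}X'\simeq W_1$ persists, as does the stable polarization of $X_1$.

First attach finitely many cells of dimension at most $n-1$ to make $X'\to P$ an $(n-1)$-connected map. Then $W_1\to\cU=N\cup_{N\times S^1}P$ is $(n-1)$-connected, and in particular it is an isomorphism on $\pi_1$. Take homology with coefficients in $\Z[\pi_1W]$. The composition $W\to W_1\to\cU$ is a homotopy equivalence, so
\[H_k(W_1,W)\cong H_{k+1}(\cU,W_1),\]
and this group vanishes for $k<n-1$. The handle chain complex of $(W_1,W)$ is finite, free and based, and lies in degrees at most $n-1$. Therefore $M=H_{n-1}(W_1,W)$ is finitely generated and stably free. After attaching some trivial $(n-1)$-cells, $M$ is free and has a basis such that killing this basis leaves an acyclic complex with zero Whitehead torsion.

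The Mayer--Vietoris sequence contains
\[H_n(P,X')\longrightarrow H_n(\cU,W_1)\cong M\longrightarrow H_{n-1}(N\times S^1,F')=0.\]
The map $\pi_1P\to\pi_1\cU$ is onto. So by the relative Hurewicz theorem, $\pi_n(P,X')\to H_n(P,X')$ is onto. We can therefore lift the chosen basis of $M$ to $\pi_n(P,X')$, and attach $n$-cells along the lifts.

Now $W\subset W_1$ is a simple homotopy equivalence, and the cobordism between $\partial W$ and $\partial W_1$ is flexible. All handles of $W_1$ have index at most $n$, and $n\geq3$. So both boundaries, and the cobordism, have fundamental group $\pi_1W$. By the s-cobordism theorem the cobordism is a product, and Theorem \ref{t:hcob} gives
\[W\sim W_1\sim G\cup_FX_1.\]

\emph{Step 4: the polarized part.} The pair $(X_1,F)$ satisfies the hypotheses of Theorem \ref{t:agen}. Apply that theorem, and cap off the Legendrian $B$ as explained after it. By (W1) and Proposition \ref{p:model}(1), the resulting skeleton of $G\cup_FX_1$ is arboreal with smooth boundary. \qed

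\section{Obstructions and examples}\label{s:cons}

\subsection{Chern classes}

\begin{proof}[Proof of Theorem \ref{t:six}(2) and (3)]
Take a polarization with any axis $\Sigma$. Over $P$, the real structure $E$ gives an isomorphism $\overline V\cong V$. Over $\Sigma\times S^1$ it differs by $\mathrm{id}\oplus e^{i\phi}$ from the isomorphism given by $E_\Sigma\oplus\R$, and the latter extends over $\Sigma\times D^2$. So $[V]-[\overline V]$ is the pullback of a generator of $\widetilde K(S^2)$ under the collapse map $\cU\to D^2/S^1$. Hence
\[c(V)=(1+u)\,c(\overline V),\]
where $u$ is, up to sign, the Thom class of $\Sigma\times D^2$. Comparing terms of degree two gives $u=2c_1$. The terms $c_{2k}$ give $uc_{2k-1}=0$, and the terms $c_{2k+1}$ give $2c_{2k+1}=uc_{2k}$. This proves (2).

Let $W=\C P^4\setminus D$ with $D$ a smooth cubic, and let $x$ be the hyperplane class. By the Lefschetz theorem $H^2(D)=\Z x$. The Gysin sequence $H^2(D)\to H^4(\C P^4)\to H^4(W)$ then shows that $x^2$ has order three in $H^4(W)$. Since $c_1(W)=5x$, we get $2c_1^2=50x^2\neq0$. This is unchanged by multiplying $W$ by $\C^k$.
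\end{proof}

\subsection{Axes of small dimension}

Let $\LL_r=U(r)/O(r)$, with $r$ large, and put
\[\JJ=\LL_{r+1}\cup_{\LL_r\times S^1}(\LL_r\times D^2),\]
where the attaching map is $(E,e^{i\phi})\mapsto E\oplus e^{i\phi/2}\R$. The group $U(r)$ acts on $\JJ$, so $TW\oplus\C^{r-n}$ has an associated bundle $\JJ(W)$. A polarization with axis gives a section of $\JJ(W)$.

Conversely, suppose $W$ has the homotopy type of a finite simplicial complex of dimension $d$. Make a section of $\JJ(W)$ transverse to $\LL_r\times\{0\}$ over this complex. The preimage of a small disk around $0$ is a product $\Sigma\times D^2$ with $\dim\Sigma\leq d-2$. Expanding the disk gives a polarization with axis $\Sigma$.

\begin{prop}\label{p:stable}
Suppose $W^{2n}$ has the homotopy type of a finite complex of dimension $d$, where $n\geq\max(3,2d-3)$. Then $W$ is arborealizable if and only if $\JJ(W)$ has a section.
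\end{prop}

\begin{proof}
One direction follows from Theorem \ref{t:main}. For the other, a section gives an axis $\Sigma$ with $2\dim\Sigma\leq n-1$. In this range, general position lets us thicken the cells of $\Sigma$ one at a time to handles of dimension $n-1$, with framings prescribed by $E_\Sigma$. This yields a compact $(n-1)$-manifold $N\simeq\Sigma$ with $TN$ stably isomorphic to $E_\Sigma$. Now apply Lemma \ref{l:axis} and Theorem \ref{t:main}.
\end{proof}

\begin{lemma}\label{l:J}
The space $\JJ$ is $2$-connected, and the map $\pi_3\LL_{r+1}\to\pi_3\JJ$ is zero.
\end{lemma}

\begin{proof}
We have $\pi_1\LL_{r+1}=\Z$ and $\pi_2\LL_{r+1}=H_2\LL_{r+1}=\Z/2$. The loop $e^{i\phi/2}\R$ generates $\pi_1$. So $\JJ$ is simply connected, and $H_2(\JJ,\LL_{r+1})=\Z\to H_1\LL_{r+1}$ is an isomorphism. The image of $H_3(\JJ,\LL_{r+1})=H_1\LL_r$ in $H_2\LL_{r+1}$ contains the torus $e^{i\psi/2}\R\oplus e^{i\phi/2}\R$, on which the tautological bundle has $w_2\neq0$. Hence $H_2\JJ=0$.

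It follows that $\pi_3\JJ=H_3\JJ$. Every element of $\pi_3\LL_{r+1}$ comes from $SU(3)/SO(3)$, and $H_3(SU(3)/SO(3);\Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:six}(1)]
By Lemma \ref{l:J}, $\JJ(W)$ has a section over any $3$-complex. Apply Proposition \ref{p:stable} with $d=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}(2)]
Over $S^4$, the obstruction to a section of $\JJ(W)$ is the image of the obstruction to a stable polarization under $\pi_3\LL_{r+1}\to\pi_3\JJ$. It vanishes by Lemma \ref{l:J}. Smooth transversality gives an axis $\Sigma\subset S^4$ which is a closed framed surface, and hence orientable.

We may assume that $\Sigma$ is connected. Indeed, join two components by an arc in $P$. Since $\pi_1(\LL_{r+1},\LL_r)=0$, the section along the arc can be pushed into $\LL_r\times\{1\}$ and then across the center of $D^2$. This tubes the two components together.

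On $\Sigma\times S^1$ we have $w_3(E)=a\,w_2(E_\Sigma)$, where $a$ generates $H^1(S^1;\Z/2)$. Since $\Sigma\times S^1=\partial P$ and $E$ is defined on $P$, this class evaluates to zero. So $w_2(E_\Sigma)=0$, and $E_\Sigma$ is stably isomorphic to the line bundle $\det E_\Sigma$. The associated interval bundle is a compact $3$-manifold $N\simeq\Sigma$ with stable tangent bundle $E_\Sigma$. Apply Lemma \ref{l:axis} and Theorem \ref{t:main}.
\end{proof}

\subsection{The smoothness of the axis is a real condition}

\begin{proof}[Proof of Theorem \ref{t:ex}(1)]
Using Lemma \ref{l:surgery} one cell at a time, build Weinstein domains $W\simeq S^2$ and $W'\simeq S^2\times\C P^3$ of dimension $16$, with stable tangent bundles $\mathcal O(1)$ and its pullback respectively. Stably isomorphic complex bundles of rank $8$ over an $8$-complex are isomorphic. So the projection $g$ satisfies $g^*TW\cong TW'$. By Theorem \ref{t:six}(1), $W$ is arborealizable.

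Suppose $W'$ has a smooth axis $N^7$. Let $z$ be the fundamental class of $S^2\times\C P^3$, and let $x$ generate $H^2(\C P^3)$. The class $2c_1$ is, up to sign, the Thom class of $N\times D^2$. So $2c_1\cap z$ is the image of a class in $H_6(N;\Z)$. This class is dual to a degree one cohomology class with twisted integer coefficients, so it is represented by a closed oriented hypersurface $Z\subset N$, possibly one-sided. We have $\langle x^3,Z\rangle=\pm2$. Modulo $2$-torsion, we also have $p_1(Z)=p_1(N)|_Z=-c_2(V)|_Z=0$.

A closed oriented $4$-manifold in $Z$ dual to $x$ then has Pontryagin number
\[\langle p_1(Z)\,x-x^3,Z\rangle=\mp2.\]
By the signature theorem this number is divisible by three, which is a contradiction.
\end{proof}

\end{document}
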